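# Virtual flatness without properness, and beyond polynomial growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baumgartner, Schlichting and Willis asked whether a group of automorphisms of a totally disconnected, locally compact group is virtually flat if its orbits in the space of compact open subgroups are quasi-isometric to $\mathbb R^n$. They proved this when some orbit is proper. We answer the question affirmatively in general, with an optimal bound on the index. We also weaken their hypothesis of polynomial growth to a bound $R^{c(\log R)^{1/3}}$ on covering numbers along a sequence of radii. For this we prove that a vertex-transitive graph satisfying such a growth bound has polynomial growth. Even for Cayley graphs, this widens the growth gap $R^{c(\log\log R)^c}$ of Shalom and Tao.

## 1. Introduction

Let $G$ be a totally disconnected, locally compact (t.d.l.c.) group. The group $\operatorname{Aut}(G)$ of bicontinuous automorphisms acts isometrically on the set $\mathcal B(G)$ of compact open subgroups, with metric
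$$d(V,W)=\log\big([V:V\cap W]\,[W:V\cap W]\big).$$
The *scale* of $h\in\operatorname{Aut}(G)$ is $s(h)=\min_V[hV:hV\cap V]$. A group $H\le\operatorname{Aut}(G)$ is *flat* if a single $V$, called *minimizing*, attains this minimum for every $h\in H$.

Distinct points of $\mathcal B(G)$ are at distance at least $\log2$. A subspace is therefore *proper* exactly when its bounded subsets are finite. It is *coarsely connected* if, for some $c$, any two of its points are joined within it by a finite chain with steps of length at most $c$.

For an orbit $Y=H\cdot O$, let $N_r(R)\in\mathbb N\cup\{\infty\}$ be the least number of balls of radius $r$ in $Y$ that cover a ball of radius $R$ in $Y$. All balls are closed.

### Previous results

Baumgartner, Schlichting and Willis [BSW] proved that $H$ is virtually flat of finite rank if it has an orbit that is **proper**, coarsely connected and of **polynomial growth**. They asked whether an orbit quasi-isometric to $\mathbb R^n$ suffices, with no properness assumption. I know of no earlier solution. The space $\mathcal B(G)$ already fails to be proper for the additive group $\mathbb F_p((t))$.

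The growth hypothesis in [BSW] comes from Gromov's theorem [Gr], as extended to graphs and locally compact groups by Trofimov [Tr] and Losert [Lo]. The best general refinements that I know are the following.

- Shalom and Tao [ST] proved that a finitely generated group with $|B(R)|\le R^{c(\log\log R)^c}$ for one large $R$ is virtually nilpotent.
- Tessera and Tointon [TT] proved a finitary structure theorem for vertex-transitive graphs. Its threshold is ineffective, so it gives no explicit superpolynomial bound.

Larger gaps are known for restricted classes of groups; see [EMST].

### New results

**Theorem A.** *Let $G$ be any t.d.l.c. group, let $H\le\operatorname{Aut}(G)$ and $O\in\mathcal B(G)$, and put $Y=H\cdot O$. The following are equivalent.*

*(a) $H$ has a subgroup of finite index that is flat of finite rank.*

*(b) $Y$ is quasi-isometric to $\mathbb R^n$ for some $n\ge0$.*

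*(c) $Y$ is coarsely connected and, for some $r>0$,*
$$\liminf_{R\to\infty}\frac{\log N_r(R)}{(\log R)^{4/3}}<10^{-4}.$$

*When these conditions hold, the rank in (a) is $n$. The flat subgroup can be chosen normal, with index at most the largest order of a finite subgroup of $\mathrm{GL}_n(\mathbb Z)$. This index bound is optimal for every $n$.*

The implication (b)$\Rightarrow$(a) solves the problem of [BSW]. The implication (c)$\Rightarrow$(a) rests on two independent theorems. The first removes properness.

**Theorem B.** *Suppose that, for some fixed $r$, every bounded subset of $H\cdot O$ is covered by finitely many balls of radius $r$. Then there is $V\in\mathcal B(G)$ with $d(V,O)\le r$ such that $H\cdot V$ is proper.*

For a bounded orbit this gives a finite orbit, whose intersection is an invariant compact open subgroup. So Theorem B extends the theorem of Schlichting [Sc] and Bergman–Lenstra [BL], in this setting, to unbounded orbits.

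The second theorem relaxes the growth hypothesis.

**Theorem C.** *There is an absolute constant $R_0$ with the following property. Let $X$ be a connected, locally finite, vertex-transitive graph, and consider the inequality*
$$|B_X(R)|\le R^{10^{-4}(\log R)^{1/3}}.\tag{1}$$
*If (1) holds for one integer $R\ge R_0$, then $\operatorname{Aut}(X)$ has a compact open normal subgroup $K$ with virtually polycyclic quotient. If (1) holds for infinitely many integers $R$, then $\operatorname{Aut}(X)/K$ is virtually nilpotent and $X$ has polynomial growth.*

Unlike [ST], we obtain only virtual polycyclicity from a single scale. I do not claim that the exponent $1/3$ is optimal, and I do not know whether subexponential growth suffices in Theorem A.

### Results used

Besides standard functional analysis and group theory, we use the following.

**(F1)** (Willis [Wi]; see [BSW, §1].) If $H$ is flat with minimizing subgroup $V$, then the stabilizer of $V$ is the normal subgroup $H(1)=\{h\in H:s(h)=s(h^{-1})=1\}$. The quotient $H/H(1)$ is free abelian, and its rank is called the *rank* of $H$. If the rank is $n<\infty$, every $H$-orbit in $\mathcal B(G)$ is quasi-isometric to $\mathbb R^n$.

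**(F2)** (Shalom–Willis [SW]; see [BSW, §2].) If $N\trianglelefteq H\le\operatorname{Aut}(G)$, the group $N$ stabilizes a compact open subgroup, and $H/N$ is finitely generated nilpotent, then $H$ is flat of finite rank.

**(F3)** (Wolf [Wo].) A virtually polycyclic group of subexponential growth is virtually nilpotent and has polynomial growth.

The proof of Theorem C follows the descent scheme of [ST], which combines contraction of commutators with Milnor's counting argument [Mi]. In place of Kleiner's dimension bound, we construct an almost invariant subspace whose dimension is *linear* in the growth exponent. This construction makes quantitative the entropy and covariance methods of Ozawa [Oz] and Erschler–Ozawa [EO]; see also [BDKY].

## 2. Proof of Theorem B

The following lemma uses a Chabauty limit. It is an analogue of the Brezis–Lieb identity for bounded, coordinatewise convergent sequences in $\ell^1$.

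**Lemma 2.1.** *Let $(V_i)_{i\in\mathbb N}$ be a bounded sequence in $\mathcal B(G)$, and let $\omega$ be an ultrafilter on $\mathbb N$. There is $V\in\mathcal B(G)$ such that, for each $W\in\mathcal B(G)$,*
$$d(V_i,W)=d(V_i,V)+d(V,W)\quad\text{for $\omega$-almost all }i.$$

*Proof.* Let $V$ be the set of $x\in G$ such that each neighbourhood of $x$ meets $V_i$ for almost all $i$. This is a closed subgroup. For every compact open subset $C\subseteq G$,
$$C\cap V\ne\emptyset\iff C\cap V_i\ne\emptyset\text{ for almost all }i.\tag{2}$$
The forward implication is the definition. Conversely, if $C$ misses $V$, each point of $C$ has a neighbourhood that misses almost every $V_i$, and finitely many of these cover $C$.

Fix $O\in\mathcal B(G)$ and $R$ with $d(V_i,O)\le R$ for all $i$. Each $V_i$ meets at most $e^R$ left cosets of $O$. By (2) the same is true of $V$, so $V$ is compact.

For each open normal subgroup $W$ of $O$, (2) gives $(V\cap O)W=(V_i\cap O)W$ for almost all $i$. The groups $(V\cap O)W$ thus form a downward directed family of subgroups of index at most $e^R$ in $O$. Their intersection, which is $V\cap O$, is therefore one of them. Hence $V$ is open.

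For $W'\le W$ in $\mathcal B(G)$, applying (2) to the cosets of $W'$ in $W$ gives
$$[V_i\cap W:V_i\cap W']=[V\cap W:V\cap W']\quad\text{for almost all }i.$$
Use this for the inclusions $V\cap W\le W$ and $V\cap W\le V$. For almost all $i$ we obtain $V_i\cap W=V_i\cap V\cap W$ and
$$[V_i\cap V:V_i\cap W]=[V:V\cap W].$$
In terms of a left Haar measure $\mathsf m$, this reads
$$\mathsf m(V_i\cap W)=\frac{\mathsf m(V_i\cap V)\,\mathsf m(V\cap W)}{\mathsf m(V)}.$$
The lemma follows, because $d(A,B)=\log\mathsf m(A)+\log\mathsf m(B)-2\log\mathsf m(A\cap B)$. ∎

*Proof of Theorem B.* Put $Y=H\cdot O$. Let $\mathcal F$ be the closure of $\{d(y,\cdot):y\in Y\}$ in $\mathbb R^{\mathcal B(G)}$, for the topology of pointwise convergence. Call $(V,\sigma)\in\mathcal B(G)\times\mathbb R$ *good* if $\sigma+d(V,\cdot)\in\mathcal F$. The pair $(O,0)$ is good. If $(V,\sigma)$ is good, so is $(hV,\sigma)$ for each $h\in H$.

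Let $(V,\sigma)$ be good. All distances lie in the closed discrete set $\{\log1,\log2,\dots\}$. Evaluating at $V$ shows that $\sigma$ lies in this set, and that every sufficiently good approximant $y\in Y$ satisfies $d(y,V)=\sigma$.

We claim that $\sigma\le r$. Cover $\{y\in Y:d(y,V)\le\sigma\}$ by balls of radius $r$ with centres $W_1,\dots,W_k$. For small $\delta>0$, choose $y\in Y$ such that $d(y,\cdot)$ is within $\delta$ of $\sigma+d(V,\cdot)$ at $V,W_1,\dots,W_k$. Then $d(y,V)=\sigma$, so $r\ge d(y,W_j)\ge\sigma-\delta$ for some $j$. This proves the claim.

Only finitely many values of $\sigma$ can occur, so we may choose a good pair $(V,\sigma)$ with $\sigma$ maximal. After translating by an element of $H$, we have $d(V,O)=\sigma\le r$.

Suppose that $H\cdot V$ contains a bounded sequence of distinct points $V_i$. Apply Lemma 2.1 with a nonprincipal ultrafilter $\omega$, and call the resulting subgroup $V'$. At most one $V_i$ equals $V'$, so $\sigma'=\lim_\omega d(V_i,V')\ge\log2$. The functions $\sigma+d(V_i,\cdot)$ lie in $\mathcal F$ and converge pointwise along $\omega$ to $\sigma+\sigma'+d(V',\cdot)$. Hence $(V',\sigma+\sigma')$ is good, which contradicts maximality. ∎

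## 3. Reduction of Theorem C to a descent step

Let $L=\operatorname{Aut}(X)$, with the topology of pointwise convergence. Fix a vertex $o$. Its stabilizer $U$ is compact and open. For $A\subseteq L$ put $v(A)=|Ao|$, the number of left cosets of $U$ that meet $A$.

Call $S\subseteq L$ *admissible* if it is compact and symmetric and $U\subseteq S=USU$. Let $\mathcal P$ be the class of open subgroups of $L$ that have a compact open normal subgroup with virtually polycyclic quotient. This class is closed under passing to open subgroups.

**Lemma 3.1.** *Let $\Gamma'\le\Gamma\le L$ with $\Gamma'\in\mathcal P$. If $\Gamma'$ has finite index in $\Gamma$, or is normal with finitely generated abelian quotient, then $\Gamma\in\mathcal P$.*

*Proof.* In the first case replace $\Gamma'$ by its normal core. In both cases $\Gamma'$ is then normal. A virtually polycyclic group has a largest finite normal subgroup. Hence $\Gamma'$ has a largest compact normal subgroup $K'$, which is open and has virtually polycyclic quotient. By uniqueness, $K'$ is normal in $\Gamma$. Finally, virtually polycyclic groups are closed under extensions. ∎

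**Lemma 3.2.** *Let $W\le L$, and suppose that $x_j\notin\langle W,x_1,\dots,x_{j-1}\rangle$ for $1\le j\le m$. Then the $2^m$ products $x_m^{e_m}\cdots x_1^{e_1}$, with $e_j\in\{0,1\}$, lie in distinct left cosets of $W$.*

*Proof.* Suppose that two of them lie in the same coset, and let $j$ be the largest index at which their exponents differ. Cancelling on the left gives $x_j\in\langle W,x_1,\dots,x_{j-1}\rangle$. ∎

**Proposition 3.3 (descent).** *Let $T$ be an integer larger than a suitable absolute constant. Let*
$$(\log T)^{1/4}\le\kappa\le(\log T)^{1/3},\qquad \ell=\lfloor\exp(2\cdot10^6\kappa^2)\rfloor.$$
*Suppose that $S$ is admissible, $\langle S\rangle$ is not compact, and $v(S^T)\le T^\kappa$. Then there is an admissible $S'\subseteq S^\ell$ such that:*

*(i) $v((S')^n)\le T^{-1/100}\,v(S^{2\ell n})$ for all integers $n$ with $T^{1/40}\le n\le T^{1/20}$;*

*(ii) if $\langle S'\rangle\in\mathcal P$, then $\langle S\rangle\in\mathcal P$.*

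Throughout Sections 3–5, numerical inequalities are asserted for all $T$ beyond an absolute constant. Asymptotic notation is uniform in $X$, $S$ and $\kappa$. In particular, $\ell=T^{o(1)}$.

*Proof of Theorem C from Proposition 3.3.* Suppose that (1) holds for a large $R$. Put $T=\lfloor\sqrt R\rfloor$ and $\kappa=3\cdot10^{-4}(\log T)^{1/3}$. Since $2^{4/3}<3$, we have $|B_X(T^2)|\le T^\kappa$.

Put $I=\lfloor100\kappa\rfloor+1$. Then
$$I\log(2\ell)\le3\cdot10^8\kappa^3\le\tfrac1{100}\log T.$$
Consequently the integers $n_i=\lceil T^{1/40}\rceil(2\ell)^{I-i}$, for $0\le i\le I$, all lie in $[T^{1/40},T^{1/20}]$.

Let $S_0$ consist of the elements that move $o$ by distance at most one. It is admissible and generates $L$, and $v(S_0^j)=|B_X(j)|$. Suppose that $i<I$ and that an admissible $S_i\subseteq S_0^{\ell^i}$ has been constructed. Since $\ell^i\le T$, we have $v(S_i^T)\le|B_X(T^2)|\le T^\kappa$. If $\langle S_i\rangle$ is not compact, define $S_{i+1}=S_i'$ by Proposition 3.3.

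If this process reached $S_I$, then (i) would give
$$1\le v(S_I^{n_I})\le T^{-I/100}v(S_0^{n_0})\le T^{\kappa-I/100}<1.$$
So some $\langle S_i\rangle$ is compact, and hence lies in $\mathcal P$. Repeated use of (ii) gives $L\in\mathcal P$. This is the first assertion.

Now suppose that (1) holds infinitely often. The function $|B_X(j)|$ is submultiplicative, so it grows subexponentially. The compact open subgroups $K$ and $U$ are commensurable. Therefore $|B_X(j)|$ agrees, up to constant factors, with the growth function of $L/K$ for the finite generating set that is the image of $S_0$. Apply (F3). ∎

## 4. An almost invariant subspace of small dimension

Assume the hypotheses of Proposition 3.3, and put $\Gamma=\langle S\rangle$.

Successively choose $f_j\in S\setminus\langle U,f_1,\dots,f_{j-1}\rangle$ for as long as possible. By Lemma 3.2 and the bound $v(S^T)\le T^\kappa$, this stops after $q$ steps, where $1\le q\le\kappa\log_2T$. The admissible set $U\{1,f_1^{\pm1},\dots,f_q^{\pm1}\}U$ is contained in $S$ and generates $\Gamma$. It suffices to prove Proposition 3.3 for this smaller set, so from now on we assume that it equals $S$.

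Write $|g|$ for word length with respect to $S$, and put
$$\beta=\sqrt{8q},\qquad\varepsilon=T^{-1/9}.$$
Thus $2<\beta=T^{o(1)}$. For operators, $\|\cdot\|$ denotes the operator norm and $\|\cdot\|_{\rm HS}$ the Hilbert–Schmidt norm.

**Proposition 4.1.** *There exist a continuous orthogonal representation $\pi$ of $\Gamma$ on a real Hilbert space, a map $b$ from $\Gamma$ to that space satisfying*
$$b(gh)=b(g)+\pi(g)b(h),\qquad b|_U=0,$$
*and an orthogonal projection $P$ of rank $D\le720\kappa$ that commutes with $\pi(U)$, such that:*

*(a) $\|b(g)\|\le\beta|g|$ and $\|\pi(g)P-P\pi(g)\|\le\varepsilon|g|$ for all $g\in\Gamma$;*

*(b) $U_0=\{u\in U:\pi(u)P=P\}$ is an open normal subgroup of $U$ of index at most $T^{\kappa D}$;*

*(c) for each integer $1\le n\le T^{1/20}$ there is $g\in S^n$ with $\|Pb(g)\|^2\ge n/8$.*

*Proof.* Let $\mathsf m_U$ be the Haar probability measure of $U$, and set
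$$\mu=\mathsf m_U*\Big(\tfrac12\delta_1+\tfrac1{4q}\sum_{j=1}^q(\delta_{f_j}+\delta_{f_j^{-1}})\Big)*\mathsf m_U.$$
This is a symmetric probability measure with support $S$. Every nonnegative $U$-bi-invariant function $F$ satisfies
$$\max_S F\le4q\int F\,d\mu.\tag{3}$$
Let $w_j$ denote a product of $j$ independent elements with law $\mu$.

**Step 1: an eigenvector.** Let $\pi_0$ be the permutation representation on the real Hilbert space of square-summable functions on $\Gamma o$. The operator $M=\int\pi_0(s)\,d\mu(s)$ is a positive semidefinite contraction. The probability vector $M^T\delta_o$ is supported on at most $T^\kappa$ points, so
$$\|M\|^{2T}\ge\|M^T\delta_o\|^2\ge T^{-\kappa}.$$

A vector fixed by $M$ is fixed by $\Gamma$, and is therefore zero because $\Gamma o$ is infinite. Hence $1$ is not an isolated point of the spectrum of $M$. We can thus choose a spectral value $\lambda\in(0,1)$ with $\lambda^{2T}\ge T^{-\kappa}$. In particular,
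$$\lambda^{2j}\ge\tfrac12\qquad(0\le j\le\sqrt T).\tag{4}$$

Choose unit vectors $\xi_i$ with $\|M\xi_i-\lambda\xi_i\|\to0$. Replacing $\xi_i$ by $M\xi_i/\|M\xi_i\|$, we may take them to be $U$-fixed. The positive definite functions $\langle\pi_0(\cdot)\xi_i,\xi_i\rangle$ are $U$-bi-invariant. There are countably many double cosets, so a subsequence converges pointwise to a function $\varphi$.

The GNS construction gives a continuous orthogonal representation $\pi$ and a $U$-fixed unit vector $\xi$ with $\varphi(g)=\langle\pi(g)\xi,\xi\rangle$. By dominated convergence,
$$\|\pi(\mu)\xi-\lambda\xi\|^2=\iint\varphi(s^{-1}s')\,d\mu(s)\,d\mu(s')-2\lambda\int\varphi\,d\mu+\lambda^2=0.$$

Set
$$\theta=1-\lambda^2,\qquad b(g)=\theta^{-1/2}(\pi(g)\xi-\xi).$$
Then $b$ satisfies the cocycle identity and vanishes on $U$, so $b(g)$ depends only on $go$. We have $\int\|b\|^2d\mu=2/(1+\lambda)\le2$. By (3), $\|b(s)\|\le\beta$ on $S$. This proves the first half of (a).

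**Step 2: the covariance is almost invariant.** For an operator $B$, put
$$\mathcal TB=\int\pi(s)B\pi(s)^{-1}d\mu(s).$$
Let $\Pi$ be the projection onto $\mathbb R\xi$. Since $\mathbb E\,\pi(w_j)\xi=\lambda^j\xi$, the covariance operator of the random vector $b(w_j)$ is
$$C_j=\theta^{-1}(\mathcal T^j\Pi-\lambda^{2j}\Pi).$$
It is positive semidefinite, has finite rank, and commutes with $\pi(U)$. Its trace is $(1-\lambda^{2j})/\theta\le\min(j,\theta^{-1})$, and $\operatorname{tr}C_1=1$. Substitution verifies the two identities
$$C_{j+1}=\lambda^2C_j+\mathcal T^jC_1=\mathcal TC_j+\lambda^{2j}C_1.\tag{5}$$
It follows that
$$C_j-\mathcal TC_j=\theta C_j-\mathcal T^jC_1+\lambda^{2j}C_1,$$
and this operator has trace norm at most $3$.

Let $h_j$ be the Shannon entropy of $w_jo$. For $j\le T$ we have $0\le h_j\le\kappa\log T$. The sum of $1/j$ over the integers in $[T^{1/4},T^{1/2}]$ exceeds $\frac15\log T$. Hence some integer $t$ in this interval satisfies
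$$h_{t+1}-h_t\le5\kappa/t.\tag{6}$$

Put $Q=C_t/t$, so that $\operatorname{tr}Q\le1$. Then
$$\int\|\pi(s)Q\pi(s)^{-1}-Q\|_{\rm HS}^2\,d\mu(s)=2\operatorname{tr}\big((Q-\mathcal TQ)Q\big)\le6/t.$$
The integrand is $U$-bi-invariant, so (3) gives
$$\|\pi(s)Q-Q\pi(s)\|_{\rm HS}\le\sqrt{24q/t}\le T^{-1/8+o(1)}\qquad(s\in S).\tag{7}$$

**Step 3: the projection.** Put $a=1/(360\kappa)$. At most $2/a$ eigenvalues of $Q$, counted with multiplicity, are at least $a/2$. Hence $[a/2,a]$ contains an open interval of length $a^2/6$ with no eigenvalue in it. Let $P$ be the spectral projection of $Q$ for the eigenvalues above this interval, and let $E$ be its range. Then $P$ commutes with $\pi(U)$, its rank is $D\le2/a=720\kappa$, and $Q\le a$ on $E^\perp$.

In an orthonormal eigenbasis, let $Q_i$ and $P_i$ be the diagonal entries of $Q$ and $P$. They satisfy $|P_i-P_j|\le6a^{-2}|Q_i-Q_j|$. Comparing matrix entries and using (7), we obtain
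$$\|\pi(s)P-P\pi(s)\|_{\rm HS}\le6a^{-2}\|\pi(s)Q-Q\pi(s)\|_{\rm HS}\le\varepsilon\qquad(s\in S).$$
Telescoping along a word completes the proof of (a).

The space $E$ lies in the range of $C_t$, and hence in the span of $\pi(S^t)\xi$. It therefore has a basis $P\pi(g_1)\xi,\dots,P\pi(g_D)\xi$ with $g_i\in S^t$. An element of $U$ that fixes every $g_io$ fixes this basis. Each $g_io$ has a $U$-orbit of size at most $v(S^t)\le T^\kappa$. Since $U_0$ is the kernel of the action of $U$ on $E$, this proves (b).

**Step 4: the projection retains half of the variance.** We show that
$$\operatorname{tr}(PC_1)\ge\tfrac12.\tag{8}$$

We need an elementary inequality. Let $p,p'$ be finitely supported probability vectors. Suppose that a real function $f$ has variance at most $\sigma^2$ under each of them, and that its two means differ by $x$. Then
$$x^2\le(4\sigma^2+x^2)\,\|\sqrt p-\sqrt{p'}\|_2^2.\tag{9}$$
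Indeed, subtract the midpoint of the two means from $f$ and apply Cauchy–Schwarz to $\sum f(\sqrt p+\sqrt{p'})(\sqrt p-\sqrt{p'})$. The inequality follows because
$$\sum f^2(\sqrt p+\sqrt{p'})^2\le2\sum f^2(p+p')\le4\sigma^2+x^2.$$

For $s\in S$, let $p_s$ be the law of $sw_to$. Each $p_s$ has entropy $h_t$, and their average $\bar p=\int p_s\,d\mu(s)$ has entropy $h_{t+1}$. The average relative entropy of $p_s$ with respect to $\bar p$ is therefore $h_{t+1}-h_t$. This relative entropy is at least $\|\sqrt{p_s}-\sqrt{\bar p}\|_2^2$, by the inequality $\log y\ge2(1-y^{-1/2})$. The triangle inequality and (6) now give
$$\iint\|\sqrt{p_s}-\sqrt{p_{s'}}\|_2^2\,d\mu(s)\,d\mu(s')\le20\kappa/t.\tag{10}$$

Fix $s,s'\in S$, and put $z=(1-P)(b(s)-b(s'))$. If $z\ne0$, set $e=z/\|z\|\in E^\perp$ and $f(go)=\langle b(g),e\rangle$. Since
$$\mathbb E\,b(sw_t)=\theta^{-1/2}(\lambda^t\pi(s)\xi-\xi),$$
the means of $f$ under $p_s$ and $p_{s'}$ differ by $x=\lambda^t\|z\|$. We have $x^2\le4\beta^2\le at$. By (7) and the bound $Q\le a$ on $E^\perp$, the variance of $f$ under $p_s$ is
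$$t\,\langle\pi(s)Q\pi(s)^{-1}e,e\rangle\le2at.$$
The same bound holds for $s'$. Thus (4) and (9) give
$$\|z\|^2\le2x^2\le18at\,\|\sqrt{p_s}-\sqrt{p_{s'}}\|_2^2.$$
The resulting bound on $\|z\|^2$ also holds when $z=0$. Integrating and using (10), we obtain
$$2\operatorname{tr}((1-P)C_1)=\iint\|z\|^2\,d\mu(s)\,d\mu(s')\le360a\kappa=1.$$
Since $\operatorname{tr}C_1=1$, this proves (8).

**Step 5: proof of (c).** For $j<n\le T^{1/20}$, (a) and (8) give
$$\operatorname{tr}(P\,\mathcal T^jC_1)=\mathbb E\operatorname{tr}\big(\pi(w_j)^{-1}P\pi(w_j)C_1\big)\ge\tfrac12-\varepsilon j\ge\tfrac14.$$
By (5), $C_n=\sum_{j=0}^{n-1}\lambda^{2(n-1-j)}\mathcal T^jC_1$. Using (4), we conclude that
$$\mathbb E\|Pb(w_n)\|^2\ge\operatorname{tr}(PC_n)\ge n/8.\qquad∎$$

## 5. Proof of Proposition 3.3

Keep the notation of Section 4. Write $[x,y]=x^{-1}y^{-1}xy$, and put
$$\rho(g)=\|(\pi(g)-1)P\|.$$
The function $\rho$ is invariant under inversion and under conjugation by $U$. We will use three estimates:
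$$\rho(gxg^{-1})\le\rho(x)+2\varepsilon|g|,\tag{11}$$
$$\rho([x,y])\le2\rho(x)\rho(y)+2\varepsilon(|x|+|y|),\tag{12}$$
$$\|Pb(xy)-Pb(x)-Pb(y)\|\le\rho(x)\,\beta|y|.\tag{13}$$

For (11), the left side equals $\|(\pi(x)-1)\pi(g)^{-1}P\|$. Interchange $\pi(g)^{-1}$ and $P$ using Proposition 4.1(a).

For (12), put $B_x=\pi(x)-1$. The left side equals $\|(B_xB_y-B_yB_x)P\|$. We have
$$B_xB_yP=B_xPB_yP+B_x(1-P)\pi(y)P,$$
which has norm at most $\rho(x)\rho(y)+2\varepsilon|y|$. The other term is treated symmetrically.

For (13), the left side equals $\|PB_xb(y)\|$. Taking adjoints shows that $\|PB_x\|=\rho(x^{-1})=\rho(x)$.

**Step 1: a subgroup of finite index.** Put $J=33^{D^2}$ and
$$A_0=\{g\in S^{2J}:\rho(g)\le1/8\},\qquad\Gamma_0=\langle A_0\rangle.$$
We claim that $[\Gamma:\Gamma_0]\le J$. The number of left cosets of $\Gamma_0$ met by $S^j$ increases strictly with $j$ until all cosets are met. So if the claim fails, $S^J$ contains $J+1$ elements in distinct left cosets.

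The corresponding operators $P\pi(g)P$ lie in the unit ball of the $D^2$-dimensional normed space $\operatorname{End}(E)$. By comparison of volumes, this ball contains at most $33^{D^2}$ points with pairwise distances greater than $1/16$. Hence two of our elements, $g$ and $h$, satisfy $\|P(\pi(g)-\pi(h))P\|\le1/16$. Since $J=T^{o(1)}$,
$$\rho(h^{-1}g)=\|(\pi(g)-\pi(h))P\|\le\tfrac1{16}+2\varepsilon J\le\tfrac18.$$
Thus $h^{-1}g\in A_0$, a contradiction.

**Step 2: a series with abelian quotients.** Put
$$m=\lfloor(D+1)\kappa\log_2T\rfloor+1,\qquad k=\lceil\log_2\log_2T\rceil,\qquad\ell_i=2J(2m+4)^i.$$
We have $m\le(\log T)^2$ and $720^2\log33<1.9\cdot10^6$. Consequently
$$\log\ell_{k+1}\le1.9\cdot10^6\kappa^2+O((\log\log T)^2).$$
Since $\kappa^2\ge(\log T)^{1/2}$, it follows that $\ell_{k+1}\le\ell$.

For $0\le i\le k$ define
$$A_{i+1}=U_0\cup\{g[x,y]g^{-1}:x,y\in A_i,\ g\in A_i^m\},\qquad\Gamma_{i+1}=\langle A_{i+1}\rangle.$$
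By induction, each $A_i$ is symmetric, contains $U_0$, is invariant under conjugation by $U$, and lies in $S^{\ell_i}$. In particular, each $\Gamma_i$ is open.

We claim that $\Gamma_{i+1}$ is normal in $\Gamma_i$, with finitely generated abelian quotient. For $0\le j\le m$, let $\Lambda_j$ be generated by $U_0$ and the elements $g[x,y]g^{-1}$ with $x,y\in A_i$ and $g\in A_i^j$. Thus $\Lambda_0\le\dots\le\Lambda_m=\Gamma_{i+1}$.

If all these inclusions were strict, Lemma 3.2 would give $2^m$ distinct left cosets of $U_0$ meeting $S^{m\ell}\subseteq S^T$. But by Proposition 4.1(b), $S^T$ meets at most $T^{\kappa(D+1)}<2^m$ such cosets. So $\Lambda_j=\Lambda_{j+1}$ for some $j<m$.

Conjugation by any $x\in A_i$ maps the generators of $\Lambda_j$ into $\Lambda_{j+1}$. For $u\in U_0\subseteq A_i$ this follows from $xux^{-1}=[x^{-1},u^{-1}]u$, and for the other generators it is immediate. Hence $\Lambda_j$ is normal in $\Gamma_i$. It contains all commutators of elements of $A_i$. It therefore equals $\Gamma_{i+1}$, and the quotient is abelian. The quotient is also discrete and generated by the image of the relatively compact set $A_i$, so it is finitely generated. This proves the claim.

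Now put
$$A=A_{k+1},\qquad S'=AU=UA.$$
The set $S'$ is symmetric and is a finite union of cosets of $U$. It is admissible and lies in $S^\ell$. If $\langle S'\rangle\in\mathcal P$, then its open subgroup $\Gamma_{k+1}$ lies in $\mathcal P$. Lemma 3.1 then shows in turn that $\Gamma_k,\dots,\Gamma_0$ and $\Gamma$ lie in $\mathcal P$. This proves (ii).

**Step 3: elements of $A$ barely change $Pb$.** Put $\eta=\varepsilon\ell$, so that $1/T\le\eta\le1/8$. Let $\rho_i=\sup_{A_i}\rho$. By (11) and (12),
$$\rho_{i+1}\le2\rho_i^2+(2m+4)\varepsilon\ell_i\le2\rho_i^2+\eta\le\max(4\rho_i^2,2\eta).$$
Since $\rho_0\le1/8$, induction gives $\rho_i\le\max(\frac14\,2^{-2^i},2\eta)$. By the choice of $k$, we obtain $\rho_k\le2\eta$.

A conjugate of a commutator is the commutator of the conjugates. By (11), every $z\in A\setminus U_0$ can therefore be written as $z=[x,y]$ with $|x|,|y|\le\ell$ and $\rho(x),\rho(y)\le3\eta$. Three applications of (13) show that $Pb(z)$ is within $(3+2+1)\cdot3\eta\beta\ell$ of
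$$Pb(x^{-1})+Pb(y^{-1})+Pb(x)+Pb(y).$$
Applying (13) to $x^{-1}x$ and to $y^{-1}y$ bounds the norm of this sum by $6\eta\beta\ell$. Since $b$ vanishes on $U_0$, we conclude that
$$\|Pb(z)\|\le24\,\varepsilon\beta\ell^2\qquad(z\in A).$$

Let $T^{1/40}\le n\le T^{1/20}$. For $g\in S^{2\ell n}$ and $z\in A$, Proposition 4.1(a) gives
$$\|Pb(gz)-Pb(g)\|=\|P\pi(g)b(z)\|\le\|Pb(z)\|+2\varepsilon\ell n\cdot\beta\ell\le26\,\varepsilon\beta\ell^2n.$$
Summing along a word of length $n$ in $A$, we find that for all $g\in S^n$ and $w\in A^n$,
$$\|Pb(gw)-Pb(g)\|\le26\,\varepsilon\beta\ell^2n^2\le T^{1/10-1/9+o(1)}<1.\tag{14}$$

**Step 4: disjoint translates.** By Proposition 4.1(c), some word of length $n$ in $S$ has $\|Pb\|\ge\sqrt{n/8}$. Along the prefixes of this word, $\|Pb\|$ starts at zero and changes by at most $\beta$ at each step.

For each integer $j\ge0$ with $2\beta j\le\sqrt{n/8}$, let $g_j\in S^n$ be the first prefix with $\|Pb(g_j)\|\ge2\beta j$. Then $\|Pb(g_j)\|<2\beta j+\beta$. The vectors $Pb(g_j)$ are therefore pairwise more than $\beta>2$ apart. Their number is at least
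$$\frac{\sqrt{n/8}}{2\beta}\ge T^{1/80-o(1)}\ge T^{1/100}.$$

Since $b(g)$ depends only on $go$, (14) shows that the sets $g_jA^no$ are pairwise disjoint. They lie in $S^{2\ell n}o$. Each has cardinality $v((S')^n)$, because $(S')^n=A^nU$. This proves (i). The proofs of Proposition 3.3 and Theorem C are complete. ∎

## 6. Proof of Theorem A

**(a)$\Rightarrow$(b).** Let $H_0$ be flat of rank $n$ and of finite index in $H$. Then $Y$ is a finite union of $H_0$-orbits, each at finite Hausdorff distance from $H_0\cdot O$. By (F1), $Y$ is quasi-isometric to $\mathbb R^n$. Euclidean spaces of different dimensions are not quasi-isometric, so this also proves the assertion about the rank.

**(b)$\Rightarrow$(c).** Coarse connectedness is a quasi-isometry invariant. Fix a quasi-isometry $Y\to\mathbb R^n$ and take $r$ sufficiently large. Every $r$-separated subset of a ball of radius $R\ge1$ in $Y$ then maps injectively to a $1$-separated subset of a Euclidean ball of radius $O(R)$. Taking a maximal such subset gives $N_r(R)=O(R^n)$.

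**(c)$\Rightarrow$(a).** The number $N_r(R)$ is finite for arbitrarily large $R$. Theorem B therefore gives $V$ with $d(V,O)\le r$ and $H\cdot V$ proper.

Suppose that $Y$ is connected by chains with steps of length at most $c$. Let $X$ be the graph with vertex set $H\cdot V$, in which distinct vertices are adjacent when their distance is at most $c+2r$. Since $d(hV,hO)\le r$ for all $h\in H$, this graph is connected. It is locally finite, and $H$ acts transitively on its vertices.

Let $M_0<\infty$ be the number of points of $H\cdot V$ within distance $3r$ of $V$. If $hV$ is at graph distance at most $j$ from $V$, then $d(hO,O)\le(c+2r)j+2r$. Also, $d(hO,h'O)\le r$ implies $d(hV,h'V)\le3r$. Hence
$$|B_X(j)|\le M_0\,N_r\big((c+2r)j+2r\big).$$
Take $j=\lfloor(R-2r)/(c+2r)\rfloor$ along a sequence of radii realizing the lower limit in (c). Since $\log j/\log R\to1$, inequality (1) holds for infinitely many radii.

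By Theorem C, there is a compact open normal subgroup $K$ of $\operatorname{Aut}(X)$ with finitely generated, virtually nilpotent quotient. Let $N$ be the kernel of $H\to\operatorname{Aut}(X)/K$. Then $H/N$ is also finitely generated and virtually nilpotent. The orbit $N\cdot V$ lies in a $K$-orbit, so it is finite. Thus $\bigcap_{h\in N}hV$ is a compact open subgroup stabilized by $N$. Apply (F2) to the preimage in $H$ of a nilpotent subgroup of finite index in $H/N$. This gives (a).

**The index bound.** Passing to a normal core, choose $H_0\trianglelefteq H$ of finite index and flat of rank $n$. The scale is invariant under conjugation, so $H_0(1)\trianglelefteq H$. Let $H_1$ be the kernel of the conjugation action of $H$ on $H_0/H_0(1)\cong\mathbb Z^n$. Then $H/H_1$ is a finite subgroup of $\mathrm{GL}_n(\mathbb Z)$.

The group $H_1/H_0(1)$ is finitely generated, and its centre has finite index. By Schur's theorem its commutator subgroup is finite. The preimage $N_1\le H_1$ of that commutator subgroup contains $H_0(1)$ with finite index. So $N_1$ has a finite orbit in $\mathcal B(G)$, and it stabilizes the intersection of that orbit. Since $H_1/N_1$ is finitely generated abelian, $H_1$ is flat by (F2).

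**Optimality.** Let $F\le\mathrm{GL}_n(\mathbb Z)$ be finite. Choose a finite $F$-invariant set $\Phi\subseteq\operatorname{Hom}(\mathbb Z^n,\mathbb Z)$ that contains the coordinate functionals. The group $H=\mathbb Z^n\rtimes F$ acts faithfully on $G=\mathbb Q_p^\Phi$ by
$$(z\cdot x)_\phi=p^{\phi(z)}x_\phi,\qquad(f\cdot x)_\phi=x_{\phi\circ f}.$$
No nonzero $z\in\mathbb Z^n$ stabilizes a compact open subgroup. By (F1) and (F2), $\mathbb Z^n$ is therefore flat of rank $n$.

Let $H'\le H$ be flat and of finite index. By (F1), its commutator subgroup stabilizes a compact open subgroup. If an element of $H'$ had nontrivial image in $F$, its commutator with a suitable element of $H'\cap\mathbb Z^n$ would be a nonzero element of $\mathbb Z^n$. This is impossible. Hence $H'\le\mathbb Z^n$ and $[H:H']\ge|F|$. ∎

**Remark.** Coarse connectedness cannot be dropped from (c). Let $G$ be the restricted product of the groups $\mathbb F_2^{2^j}\times\mathbb F_2^{2^j}$, for $j\ge0$, relative to their first factors. Let $O$ be the product of the first factors. The group $H=\bigoplus_{j\ge0}\mathbb Z/2$ acts by interchanging the two factors in each coordinate, and
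$$d(hO,O)=2\log2\sum_{j\in\operatorname{supp}h}2^j.$$
This orbit is proper, unbounded and of linear growth. By (F1), a flat torsion group has bounded orbits, so $H$ is not virtually flat.

## References

- [BDKY] I. Benjamini, H. Duminil-Copin, G. Kozma, A. Yadin, *Disorder, entropy and harmonic functions*, Ann. Probab. 43 (2015).
- [BL] G. Bergman, H. Lenstra, *Subgroups close to normal subgroups*, J. Algebra 127 (1989).
- [BSW] U. Baumgartner, G. Schlichting, G. Willis, *Geometric characterization of flat groups of automorphisms*, Groups Geom. Dyn. 4 (2010); arXiv:0807.5060.
- [EMST] S. Eberhard, E. Maini, L. Sabatini, G. Tracey, *Diameter bounds for arbitrary finite groups and applications*, arXiv:2604.15303.
- [EO] A. Erschler, N. Ozawa, *Finite-dimensional representations constructed from random walks*, Comment. Math. Helv. 93 (2018).
- [Gr] M. Gromov, *Groups of polynomial growth and expanding maps*, Publ. Math. IHÉS 53 (1981).
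- [Lo] V. Losert, *On the structure of groups with polynomial growth*, Math. Z. 195 (1987); part II, J. London Math. Soc. 63 (2001).
- [Mi] J. Milnor, *Growth of finitely generated solvable groups*, J. Differential Geom. 2 (1968).
- [Oz] N. Ozawa, *A functional analysis proof of Gromov's polynomial growth theorem*, Ann. Sci. Éc. Norm. Supér. 51 (2018); arXiv:1510.04223.
- [Sc] G. Schlichting, *Operationen mit periodischen Stabilisatoren*, Arch. Math. 34 (1980).
- [ST] Y. Shalom, T. Tao, *A finitary version of Gromov's polynomial growth theorem*, Geom. Funct. Anal. 20 (2010); arXiv:0910.4148.
- [SW] Y. Shalom, G. Willis, *Commensurated subgroups of arithmetic groups, totally disconnected groups and adelic rigidity*, Geom. Funct. Anal. 23 (2013); arXiv:0911.1966.
- [Tr] V. Trofimov, *Graphs with polynomial growth*, Math. USSR-Sb. 51 (1985).
- [TT] R. Tessera, M. Tointon, *A finitary structure theorem for vertex-transitive graphs of polynomial growth*, Combinatorica 41 (2021); arXiv:1908.06044.
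- [Wi] G. Willis, *Tidy subgroups for commuting automorphisms of totally disconnected groups: an analogue of simultaneous triangularisation of matrices*, New York J. Math. 10 (2004).
- [Wo] J. Wolf, *Growth of finitely generated solvable groups and curvature of Riemannian manifolds*, J. Differential Geom. 2 (1968).
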